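\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,slashed}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rm}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{{\mathrm e}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Scattering of all finite-energy solutions to the Klein-Gordon equation with exponential nonlinearity in two dimensional space\footnote{MSC classes: 35L71, 35B40, 35P25.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study defocusing Klein-Gordon equations in the plane whose model is $u_{tt}-\Delta u+u\ee^{u^2}=0$. We prove that every finite-energy solution is global and scatters in the energy space, and that the wave operators are homeomorphisms. No smallness, symmetry, additional regularity or decay of the data is assumed. Earlier large data scattering results for these equations required the energy to be at most the Moser-Trudinger threshold and the cubic term to be removed. The proof uses Morawetz identities to show that the angular part of the energy becomes small. This makes the exponential term perturbative, however large the total energy is.
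\end{abstract}

\section{Introduction}
This paper is about real-valued solutions to the Cauchy problem
\[
 \left\{\begin{array}{ll} \partial_t^2 u-\Delta u+u+f(u)=0, & (x,t)\in\Rm^2\times\Rm;\\
 (u,u_t)|_{t=0}=(u_0,u_1)\in\HH=H^1(\Rm^2)\times L^2(\Rm^2). & \end{array}\right. \quad (CP1)
\]
The nonlinearity is
\[
 f(u)=\lambda u^3+g(u),\qquad g(u)=u\left(\ee^{u^2}-1-u^2\right),\qquad \lambda\geq0.
\]
The choice $\lambda=1$ gives $u_{tt}-\Delta u+u\ee^{u^2}=0$. We put $F(u)=\int_0^uf$ and $V(u)=u^2/2+F(u)$. The flow conserves the energy
\[
 E=\int_{\Rm^2}\left(\frac12|\nabla u(x,t)|^2+\frac12|u_t(x,t)|^2+V(u(x,t))\right)dx.
\]

\subsection{Background}
In the plane every power nonlinearity is energy sub-critical. The borderline growth is $\ee^{u^2}$, by the inequality of Trudinger \cite{trudinger} and Moser \cite{moser}. In our normalization the sharp constant of that inequality singles out the energy level $2\pi$. Following Ibrahim-Majdoub-Masmoudi \cite{imm1}, the cases $E<2\pi$, $E=2\pi$ and $E>2\pi$ are called sub-critical, critical and super-critical.

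\paragraph{Power nonlinearities} Nakanishi \cite{nakanishi} proved scattering in $\HH$ for the nonlinearity $|u|^{p-1}u$, $p>3$, by a time-dependent Morawetz estimate and induction on energy. The cubic nonlinearity is mass critical. This case was settled by Killip-Stovall-Visan \cite{ksv}, using the theorem of Dodson \cite{dodson} on the cubic Schr\"odinger equation.

\paragraph{Previous results on existence} For exponential nonlinearities the small data theory is due to Nakamura-Ozawa \cite{no}. Global well-posedness for $E\leq2\pi$ was obtained in \cite{imm1}. Above this level the problem is still locally well-posed in $\HH$, but the flow is not uniformly continuous on bounded sets, see \cite{imm2}. Struwe proved that smooth data of any size nevertheless give global smooth solutions, first in the radial case \cite{struwe1} and then in general \cite{struwe2}.

\paragraph{Previous results on scattering} The closest work is Ibrahim-Majdoub-Masmoudi-Nakanishi \cite{immn}, where scattering for (CP1) is proved when
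\[
 \lambda=0\qquad\hbox{and}\qquad E\leq2\pi.
\]
Sack-Struwe \cite{sackstruwe} proved scattering without a size restriction for a different problem: the massless equation $u_{tt}-\Delta u+g(u)=0$ with smooth, compactly supported data. They use the conformal inversion, which is not suited to a mass term. To the best of our knowledge, scattering for (CP1) has remained open in the super-critical range $E>2\pi$, and for $\lambda=1$ it has been known only for small data. We settle both questions.

\subsection{Motivation and main idea}

Li-Shen-Wei \cite{lsw} studied the energy distribution of solutions to $u_{tt}-\Delta u+|u|^{p-1}u=0$ in the plane. They use the multiplier of Perthame-Vega \cite{pv}, equal to $x$ for $|x|\leq R$ and to $Rx/|x|$ for $|x|\geq R$. They complete the square in the boundary terms and keep every positive term of the resulting Morawetz identity. One conclusion is that the angular part of the energy tends to zero, and they deduce scattering results from this kind of information. We follow the same plan for (CP1).

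\paragraph{Notations} We write $\vec u=(u,u_t)$, $B_R=\{|x|<R\}$ and
\[
 e(x,t)=\frac12|\nabla u|^2+\frac12|u_t|^2+V(u),\qquad u_r=\frac{x}{|x|}\cdot\nabla u,\qquad \slashed\nabla u=\nabla u-u_r\frac{x}{|x|}.
\]
The free Klein-Gordon propagator on $\HH$ is $\mathbf S_L(t)$. We use the norms
\[
 \|w\|_X=\sup_{4\leq q<\infty}q^{-1/2}\|w\|_{L^q(\Rm^2)},\qquad \|w\|_Y=\|w\|_{L^6}+\|w\|_{L^8},\qquad \|u\|_{S(I)}=\|u\|_{L^3(I;Y)}.
\]
The inner product of $H^{-1}$ is $\langle a,b\rangle_{-1}=\langle a,(1-\Delta)^{-1}b\rangle$. A solution on a time interval $I$ is a function with $\vec u\in C(I;\HH)$ that satisfies the equation in the sense of distributions. All constants may depend on $\lambda$.

\paragraph{Morawetz estimates} We need two identities. The first one is the completed square of \cite{lsw}, localized to a light cone and applied to $u-c$ for a suitable constant $c$. It shows that the angular energy vanishes at the tip of the cone. The second one uses the truncated multiplier above with the moving radius $R=t$. It gives a version of Nakanishi's estimate \cite{nakanishi}, which says that $\nabla u+\frac xtu_t$ and $uf(u)$ are small at most large times.

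\paragraph{Main idea} The term $g(u)$ is perturbative when $\|u\|_X$ is small. For this it suffices that the derivative of $u$ in \emph{one} direction be small. This observation is due to Struwe \cite{struwe2}. Together with the first identity it gives global existence.

At large times the difficulty is that the Morawetz estimate is an average. It allows the solution to concentrate at exceptional times. When $E>2\pi$ the flow is unstable at such concentrations, which obstructs the usual induction on energy. We avoid induction on energy by three steps.
\begin{itemize}
\item The vector $\nabla u+\frac xtu_t$ equals $t^{-1}Zu$, where $Z=x\partial_t+t\nabla$ is the Lorentz boost. We find times $t_n\to+\infty$ at which, after a spatial cut-off, the pair $(Zu,\partial_tZu)$ is $o(t_n)$ in $L^2\times H^{-1}$. This weak norm is the right one, because the Morawetz density $uf(u)$ controls $f(u)$ in $H^{-1}$ at any energy.
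\item We solve the cubic equation with the data at time $t_n$. Since $Z$ commutes with the linear operator, the smallness persists, and the cubic solution is small in $X$ for \emph{all} $t\geq t_n$.
\item Hence $g$ is a small perturbation on the whole interval $[t_n,+\infty)$, and $u$ stays close to the cubic solution.
\end{itemize}
Commuting Klein-Gordon equations with boosts goes back to Klainerman \cite{klainerman}. Perturbation from the mass critical equation was used for Schr\"odinger equations by Tao-Visan-Zhang \cite{tvz} and, for an exponential nonlinearity at sub-critical energy, by Azzam \cite{azzam}.

\subsection{Main Results}

\begin{theorem}\label{main 1}
Let $\lambda\geq0$ and $(u_0,u_1)\in H^1(\Rm^2)\times L^2(\Rm^2)$. Then
\begin{itemize}
\item[(a)] The problem (CP1) has a unique solution $\vec u\in C(\Rm;\HH)$.
\item[(b)] We have $\|u\|_{S(\Rm)}+\|f(u)\|_{L^1L^2(\Rm\times\Rm^2)}<+\infty$. There exist $(u_0^\pm,u_1^\pm)\in\HH$ such that
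\[
 \lim_{t\to\pm\infty}\left\|\vec u(t)-\mathbf S_L(t)(u_0^\pm,u_1^\pm)\right\|_{H^1\times L^2}=0.
\]
\end{itemize}
\end{theorem}

\noindent Every free solution arises in this way, and exactly once.

\begin{theorem}\label{main 2}
The two maps $(u_0,u_1)\mapsto(u_0^\pm,u_1^\pm)$ are homeomorphisms of $\HH$ onto itself.
\end{theorem}

\begin{remark}
For smooth data and $\lambda=1$, part (a) of Theorem \ref{main 1} is Struwe's theorem \cite{struwe2}. Our proof for finite-energy data follows his strategy. The main new results are part (b) and Theorem \ref{main 2}. The theorems of \cite{dodson,ksv} are used only when $\lambda>0$. We do not claim that the norms in part (b) are bounded in terms of $E$ alone.
\end{remark}

\paragraph{The structure of this work} Section 2 contains the functional inequalities and the local theory. The Morawetz identities are proved in Section 3, and their consequences for the energy distribution in Section 4. Section 5 proves global existence and Section 6 proves scattering. The appendix justifies our calculations at energy regularity.

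\section{Preliminary Results}

The Taylor series of $f$ contains only odd powers of degree at least $3$, with nonnegative coefficients. Hence, for $u\in\Rm$ and $M\geq1$,
\begin{equation}\label{f1}
 uf(u)\geq4F(u)\geq\lambda u^4,\qquad |f(u/M)|\leq M^{-3}|f(u)|.
\end{equation}
We also have
\begin{equation}\label{f2}
 0\leq f'(u)\lesssim u^2\ee^{u^2},\qquad |g(u)|\leq|u|^3(\ee^{u^2}-1),\qquad |f|+|f'|+V+|V'|\lesssim\ee^{3u^2/2}.
\end{equation}
Finally, there is a constant $C_0$ such that
\begin{equation}\label{f3}
 uV'(u)\geq12V(u),\qquad |u|\geq C_0.
\end{equation}
The first lemma is a form of the improved Moser-Trudinger inequality of \cite{struwe2}.

\begin{lemma}\label{anisotropic}
For $w\in H^1(\Rm^2)$ and any unit vector $\nu\in\Rm^2$,
\[
 \|w\|_X\lesssim\|w\|_{H^1}^{3/4}\|\nu\cdot\nabla w\|_{L^2}^{1/4}\leq\|w\|_{H^1}.
\]
\end{lemma}
\begin{proof}
We may assume $\nu=(0,1)$ and $w\neq0$. Let $q\geq4$ and $1/m=1/2-1/q$. Then $\int(1+|\xi|^2)^{-m/2}d\xi=\pi(q-2)/2$. The Hausdorff-Young and H\"older inequalities give
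\[
 \|w\|_{L^q}\lesssim\|\hat w\|_{L^{q'}}\lesssim q^{1/2}\|w\|_{H^1},
\]
with constants independent of $q$. We apply this to $w(a_1x_1,a_2x_2)$, where $a_j=\|w\|_{L^2}/\|\partial_jw\|_{L^2}$, and obtain
\[
 \|w\|_{L^q}\lesssim q^{1/2}\|w\|_{L^2}^{2/q}\left(\|\partial_1w\|_{L^2}\|\partial_2w\|_{L^2}\right)^{\frac12-\frac1q}.
\]
The lemma follows because $1/2-1/q\geq1/4$.
\end{proof}

\begin{corollary}\label{small X}
\begin{itemize}
\item[(a)] Let $U_n$ be bounded in $H^1(B_1)$, and assume
\[
 \|U_n\|_{L^2(B_1)}+\|\slashed\nabla U_n\|_{L^2(B_1)}+\|\nabla U_n\|_{L^2(B_{3/4})}\to0.
\]
Then $\|\mathbf 1_{B_1}U_n\|_X\to0$.
\item[(b)] If $\|(w_0,w_1)\|_\HH\leq A$ and $t\geq1$, then
\[
 \|w_0\|_X\lesssim A^{3/4}\left(\left\|\nabla w_0+\frac xtw_1\right\|_{L^2}+At^{-1/2}\right)^{1/4}.
\]
\item[(c)] Let $\|w\|_{H^1}\leq A$ and $0<\rho\leq1$. Assume that $\|\nabla w\|_{L^2(B)}\leq\eps$ for every disc $B$ of radius $\rho$. Then $w=b+h$ with $\|b\|_{L^\infty}\leq A/\rho$ and $\|h\|_X\lesssim(A\eps)^{1/2}$.
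\end{itemize}
\end{corollary}
\begin{proof}
(a) Let $\chi\in C_c^\infty(B_{3/4})$ be radial and equal to $1$ on $B_{1/2}$. Then $\chi U_n\to0$ in $H^1$, hence in $X$. Write $(1-\chi)U_n$ as a function of the polar coordinates $(r,\theta)\in(1/2,1)\times\Rm$. Reflect it evenly across $r=1$, extend it by zero, and multiply it by a fixed cut-off in $\theta$ equal to $1$ on $[0,2\pi]$. The resulting functions $W_n$ are bounded in $H^1(\Rm^2_{r,\theta})$, and $\|\partial_\theta W_n\|_{L^2}\to0$. By Lemma \ref{anisotropic},
\[
 \|\mathbf 1_{B_1}(1-\chi)U_n\|_X\leq\|W_n\|_X\to0.
\]

(b) Take $0\leq\chi\in C_c^\infty(B_2)$ with $\sum_{k\in\mathbb Z^2}\chi(x-k)=1$, and set $\chi_k(x)=\chi(t^{-1/2}x-k)$. Let $\nu_k$ be a unit vector orthogonal to $k$. On the support of $\chi_k$ we have $|\nu_k\cdot x|\leq2t^{1/2}$. The identity
\[
 \nu_k\cdot\nabla(\chi_kw_0)=\chi_k\,\nu_k\cdot\left(\nabla w_0+\frac xtw_1\right)-\chi_k\frac{\nu_k\cdot x}{t}w_1+w_0\,\nu_k\cdot\nabla\chi_k
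\]
and the bounded overlap of the supports give
\[
 \sum_k\|\nu_k\cdot\nabla(\chi_kw_0)\|_{L^2}^2\lesssim\left\|\nabla w_0+\frac xtw_1\right\|_{L^2}^2+\frac{A^2}t,\qquad \sum_k\|\chi_kw_0\|_{H^1}^2\lesssim A^2.
\]
By bounded overlap and $\ell^2\subset\ell^q$, we have $\|w_0\|_{L^q}^2\lesssim\sum_k\|\chi_kw_0\|_{L^q}^2$ uniformly in $q\geq4$. Thus
\[
 \|w_0\|_X^2\lesssim\sum_k\|\chi_kw_0\|_{H^1}^{3/2}\|\nu_k\cdot\nabla(\chi_kw_0)\|_{L^2}^{1/2},
\]
and H\"older's inequality in $k$ proves (b).

(c) Tile the plane by squares $Q$ of side $\rho$, and let $b$ be the mean of $w$ on each square. Then $|b|\leq A/\rho$. Poincar\'e's inequality, an extension operator for the unit square and Lemma \ref{anisotropic} give $\|w-b\|_{L^q(Q)}\lesssim q^{1/2}\rho^{2/q}\|\nabla w\|_{L^2(Q)}$. Hence
\[
 \|w-b\|_X\lesssim\Big(\sum_Q\|\nabla w\|_{L^2(Q)}^4\Big)^{1/4}\leq(A\eps)^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{nonlinear}
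There is an absolute constant $\eta_0>0$ with the following properties.
\begin{itemize}
\item[(a)] If $\|w\|_X\leq\eta_0$, then $\|\ee^{6w^2}-1\|_{L^8}\lesssim\|w\|_X^2$.
\item[(b)] Let $w_j=b_j+h_j\in H^1$, with $\|b_j\|_{L^\infty}\leq K$ and $\|h_j\|_X\leq\eta_0$ for $j=1,2$. Then
\[
 \|f(w_1)-f(w_2)\|_{L^2}\lesssim\ee^{6K^2}\|w_1-w_2\|_{H^1}.
\]
\item[(c)] If $\|w_1\|_X,\|w_2\|_X\leq\eta_0$, then
\[
 \|g(w_1)\|_{L^2}\lesssim\|w_1\|_X^2\|w_1\|_Y^3,\qquad
 \|f(w_1)-f(w_2)\|_{L^2}\lesssim\left(\|w_1\|_Y^2+\|w_2\|_Y^2\right)\|w_1-w_2\|_Y.
\]
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) follows from $k^k\leq\ee^kk!$, since
\[
 \|\ee^{6w^2}-1\|_{L^8}\leq\sum_{k\geq1}\frac{6^k}{k!}\|w\|_{L^{16k}}^{2k}\leq\sum_{k\geq1}\left(96\ee\|w\|_X^2\right)^k.
\]
For (b), the bounds \eqref{f2} give
\[
 |f(w_1)-f(w_2)|\lesssim\ee^{6K^2}\sum_j\left[1+(\ee^{6h_j^2}-1)\right]|w_1-w_2|.
\]
We then use (a) and $H^1\subset L^2\cap L^{8/3}$. Part (c) follows from (a), H\"older's inequality, the bound on $g$ in \eqref{f2}, and
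\[
 |f(w_1)-f(w_2)|\lesssim\sum_jw_j^2\left[1+(\ee^{6w_j^2}-1)\right]|w_1-w_2|.\qedhere
\]
\end{proof}

Every $w\in H^1$ is the sum of a bounded function and a function of arbitrarily small $H^1$ norm. Applying part (a) to multiples of the latter, we recover the familiar fact that
\begin{equation}\label{exp integrable}
 \ee^{\alpha w^2}\in L^1_{loc}(\Rm^2)\qquad\hbox{for all } \alpha>0,\ w\in H^1(\Rm^2).
\end{equation}
The same decomposition gives the local theory, compare \cite{imm2}.

\begin{proposition}[Local theory]\label{local}
For any data in $\HH$, (CP1) has a unique maximal solution $\vec u\in C((T_-,T_+);\HH)$. On compact subintervals of the lifespan it depends continuously on the data. If $T_+<+\infty$, then $f(u)\notin L^1([0,T_+);L^2)$.
\end{proposition}
\begin{proof}
By Lemmas \ref{anisotropic} and \ref{nonlinear}(b), the map $f:H^1\to L^2$ is Lipschitz on some neighbourhood of any given compact subset of $H^1$. Picard iteration of Duhamel's formula in a small ball around $\mathbf S_L(t)(u_0,u_1)$ gives a local solution. Gronwall's inequality gives uniqueness and continuous dependence. If $T_+<+\infty$ and $f(u)\in L^1([0,T_+);L^2)$, then $\vec u(t)$ converges in $\HH$ as $t\to T_+$. The solution can then be continued, contrary to maximality.
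\end{proof}

\begin{proposition}[Strichartz estimates]
If $v_{tt}-\Delta v+v=N$ on $\Rm^2\times I$ and $t_0\in I$, then
\begin{align}
 \sup_{t\in I}\|\vec v(t)\|_\HH+\|v\|_{S(I)}+\|v\|_{L^{8/3}L^8}&\lesssim\|\vec v(t_0)\|_\HH+\|N\|_{L^1L^2};\label{strichartz}\\
 \sup_{t\in I}\|\vec v(t)\|_{L^2\times H^{-1}}&\lesssim\|\vec v(t_0)\|_{L^2\times H^{-1}}+\|N\|_{L^{3/2}L^{6/5}}.\label{dual strichartz}
\end{align}
The space-time norms are taken over $I$, and the constants do not depend on $I$.
\end{proposition}
\begin{proof}
Let $\Lambda=\sqrt{1-\Delta}$. The standard Strichartz estimate (see, for example, \cite{ksv}) reads
\[
 \|\ee^{it\Lambda}\phi\|_{L^qL^r(\Rm\times\Rm^2)}\lesssim_q\|\phi\|_{H^{2/q}},\qquad 2<q\leq\infty,\quad\frac1q+\frac1r=\frac12.
\]
Thus the energy norm of a free solution controls its $L^3L^6$ and $L^{8/3}L^8$ norms. It also controls the $L^\infty L^8$ norm, hence the $L^3L^8$ norm. Duhamel's formula gives \eqref{strichartz}. The dual of the $L^3L^6$ bound is $\|\int\ee^{-is\Lambda}N(s)ds\|_{H^{-1}}\lesssim\|N\|_{L^{3/2}L^{6/5}}$, which gives \eqref{dual strichartz}.
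\end{proof}

\begin{theorem}[Killip-Stovall-Visan \cite{ksv}, Dodson \cite{dodson}]
Let $\lambda\geq0$. Every real-valued solution to
\begin{equation}\label{cubic}
 w_{tt}-\Delta w+w+\lambda w^3=0,\qquad x\in\Rm^2,
\end{equation}
with $\|\vec w(t_0)\|_\HH\leq A$ is global and satisfies $\|w\|_{L^4(\Rm^2\times\Rm)}\leq C(A)$.
\end{theorem}

The cited result is the case $\lambda=1$. Other positive values reduce to it by considering $\lambda^{1/2}w$, and the case $\lambda=0$ is the Strichartz estimate. We use the theorem in the form
\begin{equation}\label{cubic bound}
 \sup_{t\in\Rm}\|\vec w(t)\|_\HH+\|w\|_{S(\Rm)}\leq C(A).
\end{equation}
The first term is bounded by energy conservation. For the second, note that
\[
 \|w^3\|_{L^1L^2}\leq\|w\|_{L^4L^4}\|w\|_{L^{8/3}L^8}^2.
\]
We split $\Rm$ into $C(A)$ intervals on which the $L^4L^4$ norm is small in terms of $A$. On each of them \eqref{strichartz} and a continuity argument give the bound.

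\section{Morawetz Identities and Estimates}

Let $\ell=\frac12|u_t|^2-\frac12|\nabla u|^2-V(u)$, so that $e+\ell=|u_t|^2$. For any constant $c$, a solution satisfies
\begin{align}
 \partial_te&=\dv(u_t\nabla u);\label{law 1}\\
 \partial_t(u_t\partial_ju)&=\dv(\partial_ju\,\nabla u)+\partial_j\ell;\label{law 2}\\
 \partial_t\big((u-c)u_t\big)&=\dv\big((u-c)\nabla u\big)+|u_t|^2-|\nabla u|^2-(u-c)V'(u).\label{law 3}
\end{align}
These laws, and their integration below, are justified in the appendix. The first one gives conservation of energy and finite speed of propagation of energy: for $t\geq t_0$,
\begin{equation}\label{finite speed}
\begin{aligned}
 \int_{|x-x_0|<R-(t-t_0)}e(x,t)dx&\leq\int_{|x-x_0|<R}e(x,t_0)dx,\\
 \int_{|x|>R+(t-t_0)}e(x,t)dx&\leq\int_{|x|>R}e(x,t_0)dx.
\end{aligned}
\end{equation}

\subsection{Morawetz identity in a cone}

\begin{proposition}\label{cone identity}
Let $u$ be a solution on the time interval $(0,T]$, and let $\psi(y)=u(y,|y|)$. Then $\psi\in H^1(B_T)$. For all $c\in\Rm$ and $0<t\leq T$ we have
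\begin{align*}
 &\int_{|x|<t}\left(\frac{t^2-|x|^2}{2t^2}|u_r|^2+\frac12\left|u_t+\frac{|x|}tu_r+\frac{u-c}{2t}\right|^2+\frac{3|u-c|^2}{8t^2}+\frac{|\slashed\nabla u|^2}2+V(u)\right)dx\\
 &\qquad=\frac1{4t}\int_{|y|=t}|\psi-c|^2d\sigma+\frac1t\int_{|y|<t}\left(|y||\psi_r|^2+\frac12(\psi-c)\psi_r\right)dy\\
 &\qquad\qquad+\frac1t\int_0^t\int_{|x|<s}\left(3V(u)-\frac12(u-c)V'(u)\right)dx\,ds.
\end{align*}
Here the left hand side is evaluated at time $t$, and $\sigma$ is arc length.
\end{proposition}
\begin{proof}
Integration of \eqref{law 1} over a truncated cone gives
\[
 \int_{s<|y|<t}\left(\frac12|\nabla\psi|^2+V(\psi)\right)dy=\int_{|x|<t}e(x,t)dx-\int_{|x|<s}e(x,s)dx\leq E.
\]
We have $V(\psi)\geq\psi^2/2$, and a point is removable for $H^1$ functions in the plane. So $\psi\in H^1(B_T)$. Next we define
\[
 P=te+\left(x\cdot\nabla u+\frac{u-c}2\right)u_t,\qquad J=\left(tu_t+x\cdot\nabla u+\frac{u-c}2\right)\nabla u+x\ell.
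\]
By \eqref{law 1}--\eqref{law 3},
\begin{align*}
 \partial_tP-\dv J&=e-|\nabla u|^2-2\ell+\frac12\left(|u_t|^2-|\nabla u|^2-(u-c)V'(u)\right)\\
 &=3V(u)-\frac12(u-c)V'(u).
\end{align*}
On the cone $|x|=t$ we have $u_t+u_r=\psi_r$ and
\[
 P+\frac x{|x|}\cdot J=t|u_t+u_r|^2+\frac12(u-c)(u_t+u_r).
\]
We integrate over the part of the cone between the times $s_0$ and $t$, and let $s_0\to0^+$. The term at time $s_0$ tends to zero, because $\|u-c\|_{L^2(B_{s_0})}\lesssim s_0^{1/2}\|u\|_{L^4}+s_0|c|$. The space-time integrand is bounded above by \eqref{f3}, so we may pass to the limit in that term too. Hence $t^{-1}\int_{|x|<t}P\,dx$ is the sum of the last two terms in the proposition.

It remains to complete the square, as in \cite{lsw}:
\begin{align*}
 \frac Pt={}&\frac12\left|u_t+\frac{|x|}tu_r+\frac{u-c}{2t}\right|^2+\frac{t^2-|x|^2}{2t^2}|u_r|^2+\frac{|\slashed\nabla u|^2}2+V(u)\\
 &-\frac{x\cdot\nabla|u-c|^2}{4t^2}-\frac{|u-c|^2}{8t^2}.
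\end{align*}
The integral of the second line over $B_t$ equals
\[
 \frac3{8t^2}\int_{|x|<t}|u-c|^2dx-\frac1{4t}\int_{|y|=t}|\psi-c|^2d\sigma.\qedhere
\]
\end{proof}

\subsection{Morawetz inequality at large times}

\begin{proposition}\label{morawetz}
If $u$ is a solution on $[0,+\infty)$ with energy $E$, then
\[
 \int_1^\infty\!\!\int_{|x|<t}\frac1t\left|\nabla u+\frac xtu_t\right|^2dx\,dt+\int_1^\infty\!\!\int_{\Rm^2}\frac{uf(u)}{\max\{t,|x|\}}dx\,dt\lesssim E.
\]
\end{proposition}
\begin{proof}
Let $\Psi(y)=|y|^2/2$ for $|y|\leq1$ and $\Psi(y)=|y|-1/2$ for $|y|\geq1$. We put $y=x/t$ and $H(x,t)=t\Psi(y)$. Subscripts denote derivatives, and repeated indices are summed. We have
\[
 H_{jk}=\frac{\Psi_{jk}}t,\qquad H_{tj}=-\frac{\Psi_{jk}y_k}t,\qquad H_{tt}=\frac{\Psi_{jk}y_jy_k}t.
\]
We define
\[
 \varphi=\frac{\Delta H-H_{tt}}2=\left\{\begin{array}{ll}(2-|y|^2)/(2t),&\hbox{if }|x|\leq t;\\ 1/(2|x|),&\hbox{if }|x|\geq t.\end{array}\right.
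\]
This function is continuous across $|x|=t$. For $t\geq1$ the weights $H_t$, $\nabla H$ and $\varphi$ are bounded and Lipschitz, and $|\varphi_t|+|\nabla\varphi|\lesssim t^{-2}$. The energy controls $\|u\|_{L^2}^2$, so
\[
 \mathcal M(t)=\int_{\Rm^2}\left(H_te-u_t\nabla H\cdot\nabla u-\varphi uu_t\right)dx
\]
satisfies $|\mathcal M(t)|\lesssim E$. We use \eqref{law 1}--\eqref{law 3} with $c=0$, and $e=|u_t|^2-\ell$, to obtain
\begin{align*}
 \mathcal M'(t)={}&\int\left(H_{tt}|u_t|^2-2H_{tj}u_t\partial_ju+H_{jk}\partial_ju\,\partial_ku+2\varphi\ell\right)dx\\
 &-\int\varphi\left(|u_t|^2-|\nabla u|^2-uV'(u)\right)dx+\int u\left(\nabla\varphi\cdot\nabla u-\varphi_tu_t\right)dx\\
 ={}&\int\left(\frac{\Psi_{jk}}t(\partial_ju+y_ju_t)(\partial_ku+y_ku_t)+\varphi\big(uf(u)-2F(u)\big)\right)dx+O(Et^{-2}).
\end{align*}
The matrix $(\Psi_{jk})$ is nonnegative, and it is the identity for $|y|<1$. Moreover $2\varphi\geq1/\max\{t,|x|\}$, and $uf-2F\geq uf/2$ by \eqref{f1}. Integration in time finishes the proof.
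\end{proof}

\section{Energy Distribution}

\subsection{Near the tip of a cone}

\begin{proposition}\label{tip}
Let $u$ and $\psi$ be as in Proposition \ref{cone identity}, and let $c(t)$ be the mean of $\psi$ on $B_t$. Then $\ee^{9c(t)^2}\lesssim_ut^{-1}$, and
\[
 \lim_{t\to0^+}\int_{|x|<t}\left(\frac{t^2-|x|^2}{t^2}|u_r|^2+|\slashed\nabla u|^2+\frac{|u-c(t)|^2}{t^2}+V(u)\right)dx=0.
\]
\end{proposition}
\begin{proof}
We apply \eqref{exp integrable} to an extension of $\psi$. Jensen's inequality then gives the first claim:
\[
 \ee^{18c(t)^2}\leq\frac1{\pi t^2}\int_{B_T}\ee^{18\psi^2}dy\lesssim_ut^{-2}.
\]
Now fix $t$ and take $c=c(t)$ in Proposition \ref{cone identity}. By the Poincar\'e and trace inequalities on $B_t$, the first two terms on the right hand side are $O(\|\nabla\psi\|_{L^2(B_t)}^2)$. They tend to zero with $t$.

Consider the third term. Where $|u|\geq2|c|+C_0$, the inequality \eqref{f3} gives $(u-c)V'(u)\geq\frac12uV'(u)\geq6V(u)$, so the integrand is nonpositive. Elsewhere $u^2\leq5c^2+5C_0^2$, and by \eqref{f2} the integrand is $O(\ee^{9c^2})$. Thus the third term is at most $Ct^2\ee^{9c^2}\lesssim_ut$.
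\end{proof}

\subsection{At large times}

\begin{proposition}\label{large time}
Let $u$ be a solution on $[0,+\infty)$, and define
\[
 D(t)=\int_{|x|<4t}\left(\left|\nabla u+\frac xtu_t\right|^2+uf(u)\right)dx.
\]
Then $\displaystyle\lim_{T\to+\infty}\frac1T\int_T^{2T}D(t)dt=0$.
\end{proposition}
\begin{proof}
Proposition \ref{morawetz} covers everything except the first term in the region $t<|x|<4t$. Fix $R>0$. We test \eqref{law 1} with the weight $\min\{(|x|-t)_+,R\}$ and obtain
\[
 \int_0^\infty\!\!\int_{t<|x|<t+R}\left(\frac12|u_r+u_t|^2+\frac12|\slashed\nabla u|^2+V(u)\right)dx\,dt\leq RE.
\]
In this shell
\[
 \left|\nabla u+\frac xtu_t\right|^2\leq|\slashed\nabla u|^2+2|u_r+u_t|^2+\frac{2R^2}{t^2}|u_t|^2,
\]
so the shell does not contribute to the limit. By \eqref{finite speed}, the region $t+R<|x|<4t$ contributes at most $C\int_{|x|>R}e(x,0)dx$. We let $R\to+\infty$.
\end{proof}

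\section{Global Existence}

This section proves part (a) of Theorem \ref{main 1}. We first rule out concentration of energy.

\begin{lemma}\label{no concentration}
If $u$ is a solution on $(0,T]$, then $\displaystyle\lim_{t\to0^+}\int_{|x|<t}e(x,t)dx=0$.
\end{lemma}
\begin{proof}
Let $U^t(y)=u(ty,t)-c(t)$ for $y\in B_1$. Then $\|\nabla U^t\|_{L^2(B_1)}^2\leq2E$. By Proposition \ref{tip} and Corollary \ref{small X}(a), we have $\|\mathbf 1_{B_1}U^t\|_X\to0$ as $t\to0^+$. By \eqref{f2} and Lemma \ref{nonlinear}(a), there is $t_0>0$ such that
\[
 \int_{|x|<t}|f(u(x,t))|^2dx\lesssim t^2\ee^{6c(t)^2}\int_{B_1}\ee^{6|U^t|^2}dy\lesssim_ut,\qquad0<t\leq t_0.
\]
Let $v$ solve the linear equation $v_{tt}-\Delta v+v=-\mathbf 1_{\{|x|<t\}}f(u)$ with $\vec v(t_0)=\vec u(t_0)$. The source belongs to $L^1([0,t_0];L^2)$, so $\vec v\in C([0,t_0];\HH)$. By finite speed of propagation for the linear equation, $u=v$ in $\{|x|<t\leq t_0\}$. Hence $\int_{|x|<t}(|\nabla u|^2+|u_t|^2)dx\to0$. The integral of $V(u)$ tends to zero by Proposition \ref{tip}.
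\end{proof}

\paragraph{Proof of part (a)} By time reversal it suffices to show $T_+=+\infty$. Assume $T_+<+\infty$, and let $\eps>0$. Given $x_0\in\Rm^2$, we apply Lemma \ref{no concentration} to $u(x_0+x,T_+-t)$. We find first $t_0\in(0,T_+)$ and then $\delta>0$ such that
\[
 \int_{|x-x_0|<T_+-t_0+\delta}e(x,t_0)dx\leq\frac{\eps^2}2.
\]
By \eqref{finite speed}, the energy in $\{|x-x_0|<\delta\}$ is at most $\eps^2/2$ for all $t\in[t_0,T_+)$. If $R$ is large, the same bound holds in $\{|x|>R\}$ for all $t\in[0,T_+)$. We cover $\overline{B_{R+1}}$ by finitely many of the discs $\{|x-x_0|<\delta/2\}$. This gives $\rho\in(0,1]$ and $t_*<T_+$ such that
\[
 \|\nabla u(t)\|_{L^2(B)}\leq\eps\qquad\hbox{for all $t\in[t_*,T_+)$ and all discs $B$ of radius $\rho$}.
\]
We also have $\|u(t)\|_{H^1}\leq A=(2E)^{1/2}$. Choose $\eps$ small in terms of $A$. Corollary \ref{small X}(c) then gives $u(t)=b+h$ with $\|b\|_{L^\infty}\leq A/\rho$ and $\|h\|_X\leq\eta_0$. By Lemma \ref{nonlinear}(b) with $w_2=0$, the norm $\|f(u(t))\|_{L^2}$ is bounded on $[t_*,T_+)$. This contradicts Proposition \ref{local}. \qed

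\section{Scattering Theory}

We now prove part (b) of Theorem \ref{main 1} and Theorem \ref{main 2}, in the positive time direction. In Subsections \ref{sec good} and \ref{sec cubic} the implicit constants may depend on $E$, but not on $n$.

\subsection{Choice of good times}\label{sec good}

\paragraph{Lorentz boosts} Let $\vec v\in C(I;\HH)$ have compact support in $x$, locally uniformly in $t$. Assume $v_{tt}-\Delta v+v=N\in C(I;L^2)$. We define the $\Rm^2$-valued functions
\[
 Zv=xv_t+t\nabla v\in C(I;L^2),\qquad Z'v=x(\Delta-1)v+t\nabla v_t+\nabla v\in C(I;H^{-1}).
\]
Both depend only on $t$ and $\vec v(t)$. Since $\Delta(xv_t)=x\Delta v_t+2\nabla v_t$, we have
\begin{equation}\label{boost system}
 \partial_tZv=Z'v+xN,\qquad\partial_tZ'v=(\Delta-1)Zv+t\nabla N.
\end{equation}
Thus $Zv\in C(I;L^2)\cap C^1(I;H^{-1})$ and $(1-\Delta)^{-1}Z'v\in C(I;H^1)\cap C^1(I;L^2)$. The product rule therefore applies, and gives
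\begin{equation}\label{equipartition}
 \frac d{dt}\langle Zv,Z'v\rangle_{-1}=\|Z'v\|_{H^{-1}}^2-\|Zv\|_{L^2}^2+\langle xN,Z'v\rangle_{-1}-t\langle\dv Zv,N\rangle_{-1}.
\end{equation}

\begin{lemma}\label{good times}
Let $u$ be a global solution. There exist times $t_n\to+\infty$ and cut-off functions $\chi_n\in C_c^\infty(B_{3t_n})$, $0\leq\chi_n\leq1$, such that $v_n=\chi_nu$ satisfies
\[
 \|\vec u(t_n)-\vec v_n(t_n)\|_\HH+D(t_n)+\frac{\|Zv_n(t_n)\|_{L^2}+\|Z'v_n(t_n)\|_{H^{-1}}}{t_n}\to0.
\]
\end{lemma}
\begin{proof}
By Proposition \ref{large time} there are intervals $I_n=[T_n,T_n+1]$ with $T_n\to+\infty$ and $\int_{I_n}D(t)dt\to0$. Take $\chi\in C_c^\infty(B_3)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_2$, and put $\chi_n(x)=\chi(x/T_n)$. By \eqref{finite speed},
\[
 \sup_{t\in I_n}\|\vec u(t)-\vec v_n(t)\|_\HH^2\lesssim\int_{|x|>T_n-1}e(x,0)dx\to0.
\]
The function $v_n$ solves the linear Klein-Gordon equation with the source
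\[
 N_n=-\chi_nf(u)-2\nabla\chi_n\cdot\nabla u-u\Delta\chi_n.
\]
On distributions supported in $B_{3T_n}$, multiplication by $x$ has norm $O(T_n)$ in $H^{-1}$. Also $Zv_n=t\chi_n(\nabla u+\frac xtu_t)+tu\nabla\chi_n$. Hence, for $t\in I_n$,
\begin{equation}\label{Z bounds}
 \|Zv_n\|_{L^2}+\|Z'v_n\|_{H^{-1}}\lesssim T_n,\qquad\|Zv_n\|_{L^2}\lesssim T_nD(t)^{1/2}+1.
\end{equation}

We claim that
\begin{equation}\label{source small}
 \int_{I_n}\|N_n(t)\|_{H^{-1}}dt\to0.
\end{equation}
The last two terms of $N_n$ are $O(1/T_n)$ in $L^2$. For the first term, let $M\geq1$. We distinguish the cases $|\phi|\leq M|u|$ and $|u|<|\phi|/M$. The monotonicity of $f$ and \eqref{f1} give
\[
 |f(u)\phi|\leq Muf(u)+M^{-3}\phi f(\phi),\qquad u,\phi\in\Rm.
\]
By Lemmas \ref{anisotropic} and \ref{nonlinear}(b), we have $\int\phi f(\phi)dx\lesssim1$ for all $\phi$ in a fixed small ball of $H^1$ centred at zero. By duality,
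\[
 \|\chi_nf(u(t))\|_{H^{-1}}\lesssim MD(t)+M^{-3},\qquad t\in I_n.
\]
We integrate over $I_n$, let $n\to\infty$ and then $M\to+\infty$. This proves \eqref{source small}.

Now fix $0\leq\beta\in C_c^\infty(0,1)$ with $\int\beta=1$. We multiply \eqref{equipartition} for $v_n$ by $\beta(t-T_n)$ and integrate by parts in time. By \eqref{Z bounds} and \eqref{source small},
\begin{align*}
 \int_{I_n}\beta(t-T_n)\|Z'v_n\|_{H^{-1}}^2dt
 &\lesssim\int_{I_n}\left(\|Zv_n\|_{L^2}+\|Z'v_n\|_{H^{-1}}\right)\left(\|Zv_n\|_{L^2}+T_n\|N_n\|_{H^{-1}}\right)dt\\
 &=o(T_n^2).
\end{align*}
So the average of $D(t)+T_n^{-2}\|Z'v_n(t)\|_{H^{-1}}^2$ with the weight $\beta(t-T_n)$ tends to zero. We choose $t_n\in I_n$ at which this quantity does not exceed its average. The second bound in \eqref{Z bounds} then gives $\|Zv_n(t_n)\|_{L^2}=o(t_n)$.
\end{proof}

\subsection{The cubic flow after a good time}\label{sec cubic}

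Let $w_n$ be the solution to \eqref{cubic} with $\vec w_n(t_n)=\vec v_n(t_n)$. By \eqref{cubic bound},
\begin{equation}\label{wn bound}
 \sup_{t\in\Rm}\|\vec w_n(t)\|_\HH+\|w_n\|_{S(\Rm)}\lesssim1.
\end{equation}

\begin{lemma}\label{cubic small}
The numbers $\eps_n=\sup_{t\geq t_n}\|w_n(t)\|_X$ tend to zero.
\end{lemma}
\begin{proof}
By finite speed of propagation, $w_n$ has compact support in $x$, locally uniformly in $t$. Let $z_n=Zw_n$. We apply \eqref{boost system} with $N=-\lambda w_n^3$. It shows that $\vec z_n\in C(\Rm;L^2\times H^{-1})$ and
\[
 \partial_tz_n=Z'w_n-\lambda xw_n^3,\qquad(\partial_t^2-\Delta+1)z_n=-3\lambda w_n^2z_n.
\]
By $L^{4/3}\subset H^{-1}$ and \eqref{f1},
\[
 \lambda\|xw_n(t_n)^3\|_{H^{-1}}\lesssim\lambda t_n\|v_n(t_n)\|_{L^4}^3\leq\lambda^{1/4}t_nD(t_n)^{3/4}.
\]
Hence Lemma \ref{good times} gives $\|\vec z_n(t_n)\|_{L^2\times H^{-1}}=o(t_n)$. On any time interval $I$,
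\[
 \|w_n^2z_n\|_{L^{3/2}L^{6/5}}\leq\|w_n\|_{S(I)}^2\|z_n\|_{L^\infty L^2}.
\]
By \eqref{wn bound} we can split $[t_n,+\infty)$ into $O(1)$ intervals on which $\|w_n\|_S$ is so small that this term is absorbed in \eqref{dual strichartz}. (On the unbounded interval we apply the estimate to compact subintervals.) Iterating over the intervals, we get
\[
 \sup_{t\geq t_n}\|z_n(t)\|_{L^2}\lesssim\|\vec z_n(t_n)\|_{L^2\times H^{-1}}=o(t_n).
\]
Therefore $\sup_{t\geq t_n}\|\nabla w_n+\frac xt\partial_tw_n\|_{L^2}\to0$. Corollary \ref{small X}(b) finishes the proof.
\end{proof}

\subsection{Scattering by perturbation}

We prove part (b) of Theorem \ref{main 1}. The difference $h_n=u-w_n$ satisfies
\[
 (\partial_t^2-\Delta+1)h_n=-\lambda(u^3-w_n^3)-g(u),\qquad\|\vec h_n(t_n)\|_\HH\to0.
\]
Let $\delta\in(0,1)$ be a small constant depending only on $\lambda$. By \eqref{wn bound} we split $[t_n,+\infty)$ into intervals $[\tau_j,\tau_{j+1})$ on which $\|w_n\|_S\leq\delta$. Their number is bounded independently of $n$. For $\tau\in[\tau_j,\tau_{j+1})$ we set
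\[
 m_j(\tau)=\sup_{\tau_j\leq t\leq\tau}\|\vec h_n(t)\|_\HH+\|h_n\|_{S([\tau_j,\tau])}.
\]
This function is finite and continuous, because $u$ is global and $H^1\subset Y$.

Suppose that $m_j(\tau)\leq\delta$. If $\delta$ is small and $n$ is large, Lemmas \ref{anisotropic} and \ref{cubic small} give
\[
 \sup_{\tau_j\leq t\leq\tau}\|u(t)\|_X\leq\eps_n+Cm_j(\tau)\leq\eta_0,\qquad\|u\|_{S([\tau_j,\tau])}\leq2\delta.
\]
Then \eqref{strichartz} and Lemma \ref{nonlinear}(c) yield
\[
 m_j(\tau)\leq C\|\vec h_n(\tau_j)\|_\HH+C\delta^2m_j(\tau)+C\delta^3\left(\eps_n^2+m_j(\tau)^2\right),
\]
where $C\geq1$ depends only on $\lambda$. For small $\delta$ this implies
\begin{equation}\label{bootstrap}
 m_j(\tau)\leq2C\left(\|\vec h_n(\tau_j)\|_\HH+\eps_n^2\right).
\end{equation}
By continuity, \eqref{bootstrap} holds on all of $[\tau_j,\tau_{j+1})$ as soon as its right hand side is less than $\delta$. The number of intervals is bounded, and $\|\vec h_n(t_n)\|_\HH+\eps_n\to0$. By induction on $j$, this condition holds on every interval once $n$ is large.

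Fix such an $n$. Then $\|u\|_{S([t_n,\infty))}<+\infty$ and $\sup_{t\geq t_n}\|u(t)\|_X\leq\eta_0$. Lemma \ref{nonlinear}(c) gives $f(u)\in L^1([t_n,\infty);L^2)$. On $[0,t_n]$ both norms are finite by continuity. By Duhamel's formula, $\mathbf S_L(-t)\vec u(t)$ converges in $\HH$ to
\[
 (u_0^+,u_1^+)=(u_0,u_1)-\int_0^\infty\mathbf S_L(-s)\big(0,f(u(s))\big)ds.
\]
This completes the proof of Theorem \ref{main 1}. \qed

\subsection{Wave operators}

We prove Theorem \ref{main 2}. For $\phi\in\HH$ let $v_\phi$ be the first component of $\mathbf S_L(t)\phi$. Let $W_T$ be the Banach space of continuous functions $[T,\infty)\to X$ with finite norm
\[
 \|u\|_{W_T}=\|u\|_{S([T,\infty))}+\sup_{t\geq T}\|u(t)\|_X.
\]
We have $\|v_\phi\|_{W_T}\lesssim\|\phi\|_\HH$, and
\begin{equation}\label{free decay}
 \lim_{T\to+\infty}\|v_\phi\|_{W_T}=0.
\end{equation}
Indeed, if $\phi$ is smooth and compactly supported, then $Zv_\phi$ is a free solution and is bounded in $L^2$. So Corollary \ref{small X}(b) gives \eqref{free decay}. The general case follows by density.

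Let $\delta$ be small and $\|v_\phi\|_{W_T}<\delta$. By \eqref{strichartz} and Lemma \ref{nonlinear}(c), for both $a=T$ and $a=+\infty$ the map
\begin{equation}\label{contraction}
 u\mapsto v_\phi-\int_a^t\frac{\sin((t-s)\Lambda)}\Lambda f(u(s))ds
\end{equation}
is a contraction on $\{\|u\|_{W_T}\leq2\delta\}$. Its fixed point is a solution on $[T,\infty)$. By the same estimates, $f(u)\in L^1([T,\infty);L^2)$ depends continuously on $\phi$ in the open set $\{\|v_\phi\|_{W_T}<\delta\}$.

\paragraph{Bijectivity} Given $\phi$, choose $T$ by \eqref{free decay} and take $a=+\infty$. The fixed point scatters to $v_\phi$, and it extends to a global solution by Theorem \ref{main 1}(a). Conversely, any solution that scatters to $v_\phi$ satisfies $\|u\|_{W_T}\to0$, by Theorem \ref{main 1}(b), Lemma \ref{anisotropic} and \eqref{free decay}. For large $T$ it is therefore the fixed point of \eqref{contraction}. So there is exactly one such solution.

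\paragraph{Continuity} The case $a=+\infty$ shows that $\vec u(T)$ depends continuously on $(u_0^+,u_1^+)$. By Proposition \ref{local}, so does $(u_0,u_1)$. For the other direction, fix a solution $u$. For large $T$, the element $\phi=\mathbf S_L(-T)\vec u(T)$ is close to $(u_0^+,u_1^+)$, so $\|v_\phi\|_{W_T}<\delta$. The case $a=T$ shows that the scattering data depend continuously on $\vec u(T)$ near this solution, hence on $(u_0,u_1)$. \qed

\section{Appendix}

We justify the calculations of Section 3. Let $I$ be a compact subinterval of the lifespan, and let $u^\eps$ be the mollification of $u$ in $x$. The map $V':H^1\to L^2$ is Lipschitz near compact sets, as noted in the proof of Proposition \ref{local}. Consequently $V:H^1\to L^1$ is continuous, and $V'(u)\in C(I;L^2)$. Thus $u^\eps\in C^2(I;H^k)$ for every $k$, we have $\vec u^{\,\eps}\to\vec u$ in $C(I;\HH)$, and
\[
 R^\eps:=u^\eps_{tt}-\Delta u^\eps+V'(u^\eps)=V'(u^\eps)-(V'(u))^\eps\to0\quad\hbox{in }C(I;L^2).
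\]
The laws \eqref{law 1}--\eqref{law 3} hold classically for $u^\eps$, with the additional terms $R^\eps u_t^\eps$, $R^\eps\partial_ju^\eps$ and $R^\eps(u^\eps-c)$. When $c=0$, these terms tend to zero and all densities converge in $C(I;L^1)$. When $c\neq0$, the same holds on bounded sets. This proves the laws, and allows us to test them with the bounded Lipschitz weights used above. The inequalities \eqref{finite speed} pass to the limit in the same way.

It remains to treat the terms on the cone in Proposition \ref{cone identity}. Let $I=[s,t]$ and $\psi^\eps(y)=u^\eps(y,|y|)$. We apply the energy flux identity of the linear Klein-Gordon equation to $u^\eps-u^{\eps'}$. It shows that $\psi^\eps$ is a Cauchy family in $H^1(\{s<|y|<t\})$. Its limit is, by definition, $\psi$. The trace of $\psi$ on each circle $|y|=t'$ agrees with that of $u(\cdot,t')$, since this is true for $u^\eps$. Using an extension operator for the annulus, we also get $V(\psi^\eps)\to V(\psi)$ in $L^1$. Hence all terms on the truncated cone converge.

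\begin{thebibliography}{99}
\bibitem{azzam} A. A. Azzam. ``Scattering for the two dimensional NLS with (full) exponential nonlinearity.'' arXiv preprint, 2015.
\bibitem{dodson} B. Dodson. ``Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$.'' \textit{Duke Math. J.} 165 (2016): 3435--3516.
\bibitem{imm1} S. Ibrahim, M. Majdoub and N. Masmoudi. ``Global solutions for a semilinear, two-dimensional Klein-Gordon equation with exponential-type nonlinearity.'' \textit{Comm. Pure Appl. Math.} 59 (2006): 1639--1658.
\bibitem{imm2} S. Ibrahim, M. Majdoub and N. Masmoudi. ``Well- and ill-posedness issues for energy supercritical waves.'' \textit{Anal. PDE} 4 (2011): 341--367.
\bibitem{immn} S. Ibrahim, M. Majdoub, N. Masmoudi and K. Nakanishi. ``Scattering for the two-dimensional energy-critical wave equation.'' \textit{Duke Math. J.} 150 (2009): 287--329. arXiv:0806.3150.
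\bibitem{ksv} R. Killip, B. Stovall and M. Visan. ``Scattering for the cubic Klein-Gordon equation in two space dimensions.'' \textit{Trans. Amer. Math. Soc.} 364 (2012): 1571--1631. arXiv:1008.2712.
\bibitem{klainerman} S. Klainerman. ``Global existence of small amplitude solutions to nonlinear Klein-Gordon equations in four space-time dimensions.'' \textit{Comm. Pure Appl. Math.} 38 (1985): 631--641.
\bibitem{lsw} L. Li, R. Shen and L. Wei. ``Energy distribution of solutions to defocusing semi-linear wave equation in two dimensional space.'' arXiv:2104.13041.
\bibitem{moser} J. Moser. ``A sharp form of an inequality by N. Trudinger.'' \textit{Indiana Univ. Math. J.} 20 (1971): 1077--1092.
\bibitem{no} M. Nakamura and T. Ozawa. ``The Cauchy problem for nonlinear Klein-Gordon equations in the Sobolev spaces.'' \textit{Publ. Res. Inst. Math. Sci.} 37 (2001): 255--293.
\bibitem{nakanishi} K. Nakanishi. ``Energy scattering for nonlinear Klein-Gordon and Schr\"odinger equations in spatial dimensions 1 and 2.'' \textit{J. Funct. Anal.} 169 (1999): 201--225.
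\bibitem{pv} B. Perthame and L. Vega. ``Morrey-Campanato estimates for Helmholtz equations.'' \textit{J. Funct. Anal.} 164 (1999): 340--355.
\bibitem{sackstruwe} M. Sack and M. Struwe. ``Scattering for a critical nonlinear wave equation in two space dimensions.'' \textit{Math. Ann.} 365 (2016): 969--985.
\bibitem{struwe1} M. Struwe. ``Global well-posedness of the Cauchy problem for a super-critical nonlinear wave equation in two space dimensions.'' \textit{Math. Ann.} 350 (2011): 707--719.
\bibitem{struwe2} M. Struwe. ``The critical nonlinear wave equation in two space dimensions.'' \textit{J. Eur. Math. Soc.} 15 (2013): 1805--1823.
\bibitem{tvz} T. Tao, M. Visan and X. Zhang. ``The nonlinear Schr\"odinger equation with combined power-type nonlinearities.'' \textit{Comm. Partial Differential Equations} 32 (2007): 1281--1343.
\bibitem{trudinger} N. S. Trudinger. ``On imbeddings into Orlicz spaces and some applications.'' \textit{J. Math. Mech.} 17 (1967): 473--483.
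\end{thebibliography}

\end{document}
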